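\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title{Entropy Production without Shocks\\ in One-Dimensional Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the one-dimensional compressible Euler equations can produce entropy without forming shocks. For a general equation of state, including every polytropic ideal gas, we construct a single H\"older continuous initial datum from which every sufficiently small, sufficiently H\"older continuous history of the entropy is realized by a global H\"older continuous weak solution. The entropy production may be zero, everywhere positive, or a singular measure. The construction uses the reflection of sound by a rough entropy profile, and we prove that such roughness is necessary. The pressure and velocity of a H\"older continuous entropy solution inherit the H\"older regularity of its entropy, for exponents below $1/2$, and no entropy is produced if the entropy alone has spatial exponent above Onsager's value $1/3$. For merely continuous entropy solutions, a $1/3$ condition on the pressure alone suffices.
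\end{abstract}

\section{Introduction}

Onsager \cite{Ons} proposed that an ideal incompressible fluid can dissipate energy only if its velocity has H\"older exponent at most $1/3$. This was proved in \cite{Eyink,CET}, and convex integration \cite{DS} eventually showed the exponent to be optimal \cite{Isett}. Drivas and Eyink \cite{DE} extended the singularity theorem to the full compressible Euler system in every dimension $d\ge1$. There the anomaly is the production of entropy, and it vanishes if density, internal energy and velocity together satisfy three Besov conditions. Their examples of a nonzero anomaly are all shocks. They expected that continuous solutions could also be anomalous, and left this open.

In three dimensions, H\"older solutions of the \emph{isentropic} system that dissipate energy locally were built by Giri and Kwon \cite{GK}, following \cite{Isett2,DK}. Mao and Qu \cite{MQ} recently reached the exponent $1/3$ for that system without an entropy inequality. These constructions use shear flows, which do not exist in one dimension. There the known results point the other way. Continuous solutions of genuinely nonlinear scalar laws conserve entropy \cite{Daf}, and the entropy production of bounded entropy solutions of scalar laws is carried by countably many curves \cite{BM}. For $2\times2$ systems, Krupa and Sz\'ekelyhidi \cite{KS} found obstructions to convex integration. Chen, Vasseur and Yu \cite{CVY} obtained non-unique continuous weak solutions for a class of such systems, without imposing an entropy inequality. We know of no earlier continuous solution of one-dimensional gas dynamics that produces entropy.

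In this paper we construct such solutions, and we identify what makes them possible. The equations for density $\varrho$, velocity $v$, pressure $p$ and specific energy $E=e+\frac12v^2$ are
\begin{equation}\label{euler}
\varrho_t+(\varrho v)_X=0,\qquad (\varrho v)_t+(\varrho v^2+p)_X=0,\qquad
(\varrho E)_t+((\varrho E+p)v)_X=0 .
\end{equation}
For a continuous solution with $\varrho>0$, the mass coordinate $dx=\varrho\,dX-\varrho v\,dt$ is a $C^1$ change of variables. It preserves H\"older classes and weak solutions \cite{Wag}, and with $\tau=1/\varrho$ it turns \eqref{euler} into
\begin{equation}\label{lag}
\tau_t=v_x,\qquad v_t+p_x=0,\qquad E_t+(pv)_x=0 .
\end{equation}
We describe the gas by its specific enthalpy $H(p,s)$, where $s$ is the specific entropy. Then $\tau=H_p$, $e=H-pH_p$, and the temperature is $H_s$.

\begin{ass}\label{eos}
$H$ is smooth on an open set containing all the states considered, and there $H_p>0$, $H_s>0$ and $H_{pp}=-1/c^2<0$.
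\end{ass}

Here $c>0$ is the sound speed in the mass coordinate, that is, the acoustic impedance. A continuous weak solution $(p,v,s)$ of \eqref{lag} is an \emph{entropy solution} if $s$ is nondecreasing in $t$. Its \emph{entropy production} is the measure $\Sigma=\partial_ts$, which in Eulerian variables is $(\varrho s)_t+(\varrho sv)_X$. We write $\T=\R/2\pi\mathbb Z$. H\"older norms are taken in space and time and include the supremum norm.

Our main result says that the initial data do not determine $\Sigma$, even in the absence of shocks.

\begin{theorem}\label{main}
Suppose that $H_{ppp}\ne0$ and $H_{pps}\neq0$ at a state $(p_*,s_*)$. For every $\eta>0$ there are $\delta>0$ and one initial datum $(p_0,v_0,s_0)$ on $\T$ with the following property. For every function $S$ on $\T\times[0,\infty)$ with $S(\cdot,0)=0$ and $\|S\|_{C^{1/6}}\le\delta$, the system \eqref{lag} has a weak solution on $\T\times[0,\infty)$ with this datum such that
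\[
s(x,t)=s_0(x)+S(x,t),\qquad
\|(p-p_*,v)\|_{C^{1/16}}+\|s-s_*\|_{C^{1/24}}\le\eta .
\]
If two functions $S$ agree up to some time, so do the corresponding solutions. In particular, if $S$ is nondecreasing in $t$, we obtain a H\"older continuous entropy solution with $\Sigma=\partial_tS$.
\end{theorem}

\begin{remark}
A polytropic ideal gas has $H=Ce^{s/c_p}p^{1-1/\gamma}$, and satisfies the hypotheses at every state for every $\gamma>1$. If $S$ is a small multiple of $t/(1+t)$, entropy is produced at every point for all time. If $S$ is a small multiple of the Cantor function of $t$, the production is singular and still gives no mass to any Lipschitz curve $t\mapsto(x(t),t)$. The choice $S=0$ gives an entropy-conserving solution with the same datum. Regarded as planar flows, these solutions give continuous anomalies for the full Euler system on the torus in every dimension.
\end{remark}

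\begin{remark}
The mechanism is as follows. A sound wave of amplitude $A$ and wavenumber $k$ forces its second harmonic resonantly, with strength $A^2$. This is how shocks begin. A stationary entropy wave of amplitude $\ve$ and wavenumber $4k$ reflects sound of wavenumber $2k$. Hence a second sound wave, of amplitude only $A^2/\ve$ and moving in the opposite direction, cancels the resonant forcing. Resonant reflection by entropy waves was identified by Majda and Rosales \cite{MR}. Its ability to prevent shock formation is the subject of \cite{Pego,TY}. We use it at infinitely many scales, in an iteration of the type introduced in \cite{Nash,DS}, to obtain dissipation without shocks.
\end{remark}

The next two results are singularity theorems. Each replaces the three conditions of \cite{DE} by a condition on a single field.

\begin{theorem}\label{pressure}
Let $(p,v,s)$ be a continuous entropy solution on an open set $O\subset\R^2$. Suppose that $H_{ppp}\equiv0$, or that for every $O'\Subset O$
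\[
\|p(\cdot,\cdot+h)-p\|_{L^3(O')}^3=o(|h|)\qquad\text{as }h\to0 .
\]
Then $\Sigma=0$.
\end{theorem}

\begin{theorem}\label{entropy}
Let $(p,v,s)$ be a continuous entropy solution on $O$, with $H_{ppp}\neq0$ on its range. Suppose that $(p,v)\in C^\alpha_{loc}$ for some $\alpha>0$, however small. Let $0<\beta\le1/2$, and suppose that $s$ is $C^\beta$ in $x$, locally uniformly in $t$. Then $(p,v)\in C^{\beta'}_{loc}$ for every $\beta'<\beta$. If $\beta>1/3$, then $\Sigma=0$.

If $H_{pps}\equiv0$, the hypothesis on $s$ can be omitted, and the conclusions hold with $\beta=1/2$.
\end{theorem}

\begin{remark}
Thus neither hypothesis on $H$ in Theorem~\ref{main} can be dropped, and the entropy in that theorem has to be rough. The strong zero-viscosity limits considered in \cite{DE} are entropy solutions, so Theorems~\ref{pressure} and \ref{entropy} apply to them when $d=1$. If such a limit is H\"older continuous and anomalous, its entropy has spatial exponent at most $1/3$. This is so even though no rate is assumed for the velocity.
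\end{remark}

\begin{remark}
Two questions remain open. We do not prove that the solutions of Theorem~\ref{main} are zero-viscosity limits of Navier--Stokes solutions. We also do not claim that its exponents are optimal. Our results place the critical H\"older exponent of the entropy between $1/24$ and $1/3$.
\end{remark}

The paper is organized as follows. Section~\ref{sec:relax} introduces relaxed solutions and a causal operator that corrects one of their three defects. Section~\ref{sec:waves} gives the estimates for oscillatory waves. Sections~\ref{sec:main}--\ref{sec:entropy} prove Theorems~\ref{main}--\ref{entropy}.

\section{Relaxed Solutions and Their Defects}\label{sec:relax}

A \emph{relaxed solution} is a distributional solution $W=(\tau,v,p,E,\Phi)$ of the linear system
\begin{equation}\label{relax}
\tau_t=v_x,\qquad v_t+p_x=0,\qquad E_t+\Phi_x=0 .
\end{equation}
For any potentials $\phi$ and $\chi$, the field $(\phi_{xx},\phi_{xt},-\phi_{tt},\chi_x,-\chi_t)$ is a relaxed solution. Given also an entropy field $s$ and an enthalpy $H$, the \emph{defects} of $W$ are
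\begin{equation}\label{defects}
R=\tau-H_p(p,s),\qquad K=E+p\tau-H(p,s)-\tfrac12v^2,\qquad F=\Phi-pv .
\end{equation}
They all vanish exactly when $(p,v,s)$ solves \eqref{lag}.

\begin{lemma}\label{identity}
If $W$ is a relaxed solution, and $W,s,W_t,s_t$ are continuous, then
\begin{equation}\label{KF}
K_t+F_x=R\,p_t-H_s\,s_t .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{relax}, $v_x,p_x,\Phi_x$ are continuous. Differentiating \eqref{defects} gives
\[
K_t+F_x=Rp_t-H_ss_t+(E_t+\Phi_x)+p(\tau_t-v_x)-v(v_t+p_x).\qedhere
\]
\end{proof}

We shall see that sound waves can remove defects only in the ratio
\[
R=\Gamma K,\qquad \Gamma(p,s):=\tfrac12c^2H_{ppp} .
\]
The combination $Y=R-\Gamma K$ must be removed by other means. Let $W_*$ be the constant state with $p=p_*$, $v=0$ and zero defects for $s=s_*$. The differential of $Y$ with respect to $W$ at this state is
\begin{equation}\label{L}
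\mathcal L\,\delta W=(1-\Gamma_*p_*)\,\delta\tau+c_*^{-2}\,\delta p-\Gamma_*\,\delta E .
\end{equation}
Call an operator \emph{causal} if, for every $t_0$, its output for $t\le t_0$ depends only on its input for $t\le t_0$.

\begin{lemma}\label{inverse}
Let $\Gamma_*\ne0$ and $0<\nu<1$. There is a bounded causal linear operator $\mathcal B$ from $C^\nu(\T\times\R)$ to relaxed solutions in $C^\nu(\T\times\R)$ such that $\mathcal L\mathcal BZ=Z$.
\end{lemma}

\begin{proof}
We use a fundamental solution supported in a cone; compare \cite{OT}. Take $g\in C_c^\infty(-1,1)$ with $\int g=1$. With $\xi=x/t$, put
\[
k_0=g(\xi),\qquad k_1=-t^{-1}\xi^2g'(\xi)\qquad (t>0),
\]
and let both vanish for $t\le0$. They are smooth away from the origin and homogeneous of degrees $0$ and $-1$. The distribution $\partial_t^2k_0+\partial_xk_1$ is supported at the origin and homogeneous of degree $-2$, so it is a multiple of the Dirac mass $\delta_0$. Since $\int k_0\,dx=t_+$, it equals $\delta_0$.

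Let $\zeta(t)$ be smooth, equal to $1$ for $t\le1/2$ and to $0$ for $t\ge1$. Set $\psi_i=(\zeta k_i)*Z$. Then
\[
\partial_t^2\psi_0+\partial_x\psi_1=Z+k_2*Z,
\]
where $k_2$ is smooth and compactly supported in $\{t>0\}$. Write $k_2*Z=m(t)+\partial_x\psi_2$, with $\psi_2$ periodic and of zero mean in $x$. Define
\[
\phi=-c_*^2\psi_0,\qquad \chi=\Gamma_*^{-1}\big[(1-\Gamma_*p_*)\phi_x-\psi_1+\psi_2\big],\qquad
\mathcal BZ=(\phi_{xx},\ \phi_{xt},\ -\phi_{tt}-c_*^2m,\ \chi_x,\ -\chi_t).
\]
This is a relaxed solution, it is causal in $Z$, and \eqref{L} gives $\mathcal L\mathcal BZ=Z$. The second derivatives of $\zeta k_0$ and the first derivatives of $\zeta k_1$ are truncated Calder\'on--Zygmund kernels plus multiples of $\delta_0$. Boundedness on $C^\nu$ is therefore the classical Schauder estimate.
\end{proof}

\section{Wave Estimates}\label{sec:waves}

Let $\ell,\mu$ be small and let $\lambda$ be an integer with $\lambda\ell\mu\approx1$. Let $c\approx1$ be a function on $\T\times\R$ with $|\partial^kc|\lesssim\mu\ell^{-k}$ for $k\ge1$. Only finitely many derivatives and finitely many integers $m,n$ will be used.

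A \emph{wave of type $(m,n)$ and size $B$} is a function $w=\operatorname{Re}(b\,e^{i\lambda\vartheta})$. Here $b$ and $\vartheta-mx$ are periodic in $x$, $|\partial^kb|\lesssim B\ell^{-k}$, and on the support of $b$
\[
(\vartheta_x,\vartheta_t)=(m,nc)+O(\mu),\qquad |\partial^k\vartheta|\lesssim\mu\ell^{1-k}\quad(k\ge2).
\]
The types $(m,n)$ and $(-m,-n)$ are identified. A wave is \emph{resonant} if $m^2=n^2$. The product of waves of types $(m,n)$ and $(m',n')$ is a sum of two waves, of types $(m\pm m',n\pm n')$, and the sizes multiply. For a wave $w$ define
\[
\cD w=(\delta\tau,\delta v,\delta p)=(\phi_{xx},\phi_{xt},-\phi_{tt}),\qquad \phi=-\lambda^{-2}w .
\]
Let $\Pi$ be the Fourier multiplier in $x$ with symbol $\psi(k/\lambda)$, where $\psi\in C_c^\infty(-\frac12,\frac12)$ is even and equals $1$ on $[-\frac14,\frac14]$. On $L^\infty$, the operator $\Pi$ has norm $O(1)$ and $\partial_x^{-1}(1-\Pi)$ has norm $O(1/\lambda)$.

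\begin{lemma}\label{waves}
For a wave of type $(m,n)$ and size $B$ we have $|\partial^k\cD w|\lesssim B\lambda^k$ and
\begin{equation}\label{Dw}
\cD w=(m^2,\ mnc,\ -n^2c^2)\,w+O(B\mu),\qquad
\delta\tau+c^{-2}\delta p=(m^2-n^2)\,w+O(B\mu).
\end{equation}
If $m\neq0$, then $\Pi w=O(B\mu)$.
\end{lemma}

\begin{proof}
In $\cD w$, the leading term arises when both derivatives fall on the exponential. Every other term gains a factor $1/(\lambda\ell)\approx\mu$. This gives \eqref{Dw} and the derivative bounds.

Next write $w=\operatorname{Re}(\tilde b\,e^{i\lambda mx})$, where $|\tilde b_x|\lesssim B/\ell$. The kernel of $\Pi$ annihilates $e^{i\lambda mx}$ and has first absolute moment $O(1/\lambda)$. Subtracting from $\tilde b$ its value at the point of evaluation gives $|\Pi w|\lesssim B/(\lambda\ell)$.
\end{proof}

The last argument also applies to $f(x,\lambda x)$ when $f(x,\theta)$ is periodic with zero mean in $\theta$. It gives
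\begin{equation}\label{twoscale}
|\Pi[f(x,\lambda x)]|\lesssim\lambda^{-1}\sup|\partial_xf| .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{sec:main}

Extend $S$ by zero to negative times, and work on $\T\times\R$. Put
\[
\cM=\{2,6,8,14,18,24,42\},\qquad G(\theta)=\sum_{m\in\cM}\cos(2m\theta),\qquad \nu=10^{-4}.
\]
The elements of $\cM$ are even, and none is twice another. Let $A_0$ be small and $A_{q+1}=A_q^{29/25}$.

At step $q$ we shall add the profile $A_q^{2/3}G$, rapidly oscillating, to the entropy. To allow in advance for the mean effect of the profiles still to come, define
\[
H^q(p,s)=\mathbb E\,H\Big(p,\ s+\sum_{j\ge q}A_j^{2/3}G(\theta_j)\Big),
\]
where the $\theta_j$ are independent and uniformly distributed on $\T$. Near $(p_*,s_*)$, the difference $H^q-H$ tends to zero in every $C^k$ as $A_q\to0$.

\begin{proposition}\label{iteration}
Let $A_0$ be sufficiently small and $\|S\|_{C^{1/6}}\le A_0^3$. There are smooth relaxed solutions $W_q$, depending causally on $S$, and smooth functions $\sigma_q(x)$, independent of $S$, with the following properties. The defects of $W_q$ for the entropy $\sigma_q+S$ and the enthalpy $H^q$ satisfy
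\begin{equation}\label{ind1}
\|(R_q,K_q,F_q)\|_{C^\nu}\le A_q^2,\qquad\text{and}\qquad \|\nabla(W_q,\sigma_q)\|_{C^0}\le A_q^{-13}.
\end{equation}
Moreover
\begin{equation}\label{ind2}
\|(p,v)_{q+1}-(p,v)_q\|_{C^{1/16}}+\|(W,\sigma)_{q+1}-(W,\sigma)_q\|_{C^{1/24}}\le A_q^{1/100}.
\end{equation}
Here $\sigma_0=s_*$, and $W_0$ is the constant state with $p=p_*$, $v=0$ and zero defects for $s_*$ and $H^0$.
\end{proposition}

Theorem~\ref{main} follows at once, with $\delta=A_0^3$. The sequences converge by \eqref{ind2}, and the limits obey the stated bound if $A_0$ is small. The limit has zero defects for the enthalpy $H$ and the entropy $\lim\sigma_q+S$. By causality, its restriction to $t\le0$ does not depend on $S$. Its value at $t=0$ is the required datum.

It remains to prove the proposition. The bounds \eqref{ind1} hold for $q=0$. Assume that the construction has reached step $q$, and set
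\begin{equation}\label{par}
A=A_q,\qquad \ve=A^{2/3},\qquad \mu=A^{4/3},\qquad \ell=A^{43/3},\qquad \lambda=\lceil A^{-47/3}\rceil .
\end{equation}
Then $\ell A^{-13}=\mu$, $\lambda\ell\mu\approx1$ and $\ell^{1/6}\le A^{7/3}$. Also
\[
A\mu=\ve^2A=A^3/\ve=A^{7/3}.
\]
Implicit constants are independent of $q$, $A_0$ and $S$. In this section $c$, $\Gamma$ and unmarked derivatives of $H$ refer to $H^q$.

\medskip\noindent\emph{Removal of the Defect $Y$:}
By \eqref{ind2}, the quantity
\[
\eta_0=\|(W_q,\sigma_q+S)-(W_*,s_*)\|_{C^\nu}+\|H^q-H\|_{C^6}
\]
is as small as we wish when $A_0$ is small. Let $N$ be the constant relaxed solution with $\delta\tau=\Gamma_*$, $\delta E=1-p_*\Gamma_*$ and all other components zero. To first order at $W_*$, it changes $(R,K,F)$ by $(\Gamma_*,1,0)$. In particular $\mathcal LN=0$. For a constant $M$, consider
\[
W^\sharp=W_q+MA^2N+\mathcal BZ .
\]
Since $\mathcal L\mathcal B=I$, the map $Z\mapsto Z-Y(W^\sharp)$ has Lipschitz constant $O(\eta_0+MA^2)$ on balls of radius $O(A^2)$ in $C^\nu$. At $Z=0$ its norm is $O(A^2(1+M\eta_0+M^2A^2))$.

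Choose $A_0$ so small, depending on $M$, that $M\eta_0+MA\le1$ and the map is a contraction. Its fixed point satisfies $\|Z\|_{C^\nu}\le CA^2$, with $C$ independent of $M$. It is causal, as a limit of causal iterates. The defects of $W^\sharp$ then satisfy
\begin{equation}\label{sharp}
R^\sharp=\Gamma K^\sharp,\qquad |K^\sharp-MA^2|+|F^\sharp|\le C'A^2,
\end{equation}
with $C'$ independent of $M$. We now fix $M$ so large that $K^\sharp$ exceeds $A^2+\sup|F^\sharp|/\inf c$ everywhere, with $\inf c$ taken over a fixed neighbourhood of $(p_*,s_*)$.

\medskip\noindent\emph{Coarse-Graining:}
Let a bar denote space-time mollification at scale $\ell$, with a nonnegative kernel that averages only over the past. Put
\[
W=(\tau,v,p,E,\Phi)=\overline{W^\sharp},\qquad s=\overline{\sigma_q}+\overline S,\qquad
\bar K=\overline{K^\sharp},\qquad \bar F=\overline{F^\sharp}.
\]
On balls of radius $\ell$, the oscillation of $(W^\sharp,\sigma_q+S)$ is $O(\ell A^{-13}+A^2+\ell^{1/6})=O(\mu)$. Consequently
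\begin{equation}\label{smooth}
|\partial^k(W,s)|\lesssim\mu\ell^{-k}\quad(k\ge1),\qquad |\partial^k(\bar K,\bar F)|\lesssim A^2\ell^{-k}\quad(k\ge0).
\end{equation}
By Taylor's formula, mollification commutes with smooth functions of these fields up to $O(\mu^2)$. So \eqref{sharp} shows that the defects of $(W,s)$ are
\begin{equation}\label{cg}
(R,K,F)=(\Gamma\bar K,\ \bar K,\ \bar F)+O(\mu^2).
\end{equation}
From now on, all coefficients are evaluated at $(p,s)$.

\medskip\noindent\emph{The Entropy Profile:}
Define
\[
\sigma_{q+1}=\overline{\sigma_q}+\ve G(\lambda x),\qquad s^+=s+\ve G(\lambda x),
\]
and
\[
h(p,s,\theta)=H^{q+1}(p,s+\ve G(\theta))-H^q(p,s).
\]
By the definition of $H^q$, the function $h$ has zero mean in $\theta$. Also $h=\ve H_sG+O(\ve^2)$ in every $C^k$. We evaluate $h$ at $\theta=\lambda x$. The potential $\phi=\lambda^{-2}\partial_\theta^{-2}h_p$ gives, by \eqref{smooth},
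\begin{equation}\label{static}
(\phi_{xx},\phi_{xt},-\phi_{tt})=(h_p,0,0)+O(\ve\mu^2).
\end{equation}

\medskip\noindent\emph{The Principal Waves:}
Take smooth cutoffs $\chi_j(t)$, $j\in\mathbb Z$, supported in $(t_j,t_j+2\ell)$ with $t_j=j\ell$, such that $\sum\chi_j^2=1$ and $|\partial^k\chi_j|\lesssim\ell^{-k}$. Use the wavenumbers
\[
(k_{j+},k_{j-})=(1,3)\quad\text{for even }j,\qquad (k_{j+},k_{j-})=(7,21)\quad\text{for odd }j .
\]
Define
\[
\vartheta_{j\pm}=k_{j\pm}\big(x\mp c(x,t_j)(t-t_j)\big),\qquad b_\pm=c\,(\bar K\pm\bar F/c)^{1/2},
\]
\[
p_\pm=\sum_j\chi_jb_\pm\cos(\lambda\vartheta_{j\pm}),\qquad p_1=p_++p_-,\qquad v_1=(p_+-p_-)/c .
\]
By \eqref{smooth} and the choice of $M$, each summand is a resonant wave of type $(k,\mp k)$ and size $A$, with $k=k_{j\pm}$. Apply $-\cD/k^2$ to each summand divided by $c^2$, and add. Lemma~\ref{waves} shows that the result is
\begin{equation}\label{principal}
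(-p_1/c^2,\ v_1,\ p_1)+O(A\mu).
\end{equation}

In products of these waves, let $\langle\cdot\rangle$ denote the sum of the terms in which a phase cancels against itself. Then
\begin{equation}\label{means}
c^{-2}\langle p_1^2\rangle=\langle v_1^2\rangle=\bar K,\qquad \langle p_1v_1\rangle=\bar F .
\end{equation}
At most four waves, with distinct wavenumbers, are present at any time. Hence every other term in these products has $m\neq0$. The terms are of two kinds.
\begin{itemize}
\item Waves moving in opposite directions give nonresonant terms, with $m^2-n^2=\pm4kk'$.
\item Waves moving in the same direction give resonant terms. Their wavenumbers are $2\cdot1$, $2\cdot7$, $7\pm1$, $2\cdot3$, $2\cdot21$ and $21\pm3$. These are exactly the elements of $\cM$.
\end{itemize}

\medskip\noindent\emph{The Reflected Waves:}
For each resonant term $\operatorname{Re}(be^{i\lambda\vartheta})$ of $\frac12H_{ppp}(p_1^2-\langle p_1^2\rangle)$, written with type $(m,\pm m)$ and $m\in\cM$, form
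\[
-\frac{2}{\ve H_{pps}}\operatorname{Re}\big(b\,e^{i\lambda(\vartheta-2mx)}\big).
\]
This is a resonant wave of type $(-m,\pm m)$ and size $A^2/\ve=A^{4/3}$. Let $p_2$ be the sum of these waves. As in \eqref{principal}, there is a perturbation given by a potential whose pressure is $p_2+O(A^{4/3}\mu)$ and for which $\delta\tau+c^{-2}\delta p=O(A^{4/3}\mu)$. Consider
\begin{equation}\label{N}
\mathcal N=\ve H_{pps}\,G(\lambda x)\,(p_1+p_2)+\tfrac12H_{ppp}\big(p_1^2-\langle p_1^2\rangle\big).
\end{equation}

We claim that $\mathcal N$ is a sum of nonresonant waves with $m\ne0$ and size at most $\ve A$.
\begin{itemize}
\item The product $Gp_1$ has types $(k\pm2m',n)$, with $|n|=k$ odd and $m'\in\cM$. The first entry is odd, hence nonzero. Resonance would require $m'=k$, which is impossible because $m'$ is even.
\item The product $Gp_2$ has types $(-m\pm2m',n)$, with $|n|=m$. The first entry is nonzero because $m\ne2m'$. Resonance occurs only for the plus sign with $m'=m$. By the choice of $p_2$, these terms cancel the resonant terms of $p_1^2$ in \eqref{N} exactly.
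\end{itemize}
This proves the claim. For each wave $w$ of $\mathcal N$, of type $(m,n)$, we add the corrector $\cD w/(m^2-n^2)$.

Let $(\delta\tau,\delta v,\delta p)$ be the sum of \eqref{static}, the principal and reflected perturbations, and these correctors. It is given by a potential. By Lemma~\ref{waves},
\begin{gather}
(\delta\tau-h_p)+c^{-2}\delta p=\mathcal N+O(A^{7/3}),\qquad \delta p=p_1+p_2+O(\ve A),\label{lin}\\
(\delta\tau-h_p,\ \delta v,\ \delta p)=(-p_1/c^2,\ v_1,\ p_1)+O(A^{4/3}).\label{lead}
\end{gather}
Up to $O(A^{7/3})$, each component on the left of \eqref{lead} is a sum of waves with $m\neq0$ and size at most $A$.

Let $W^+=W+(\delta\tau,\delta v,\delta p,0,0)$, and let $R^+,K^+,F^+$ be its defects for $s^+$ and $H^{q+1}$.

\medskip\noindent\emph{The Volume Defect:}
Use $H^{q+1}(\cdot,s^+)=H^q(\cdot,s)+h$ and expand in $\delta p=O(A)$. This gives
\[
R^+=R+(\delta\tau-h_p)+c^{-2}\delta p-\ve H_{pps}G\,\delta p-\tfrac12H_{ppp}\,\delta p^2+O(\ve^2A+\ve A^2+A^3).
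\]
By \eqref{lin} and \eqref{lead}, we may replace $\ve\,\delta p$ by $\ve(p_1+p_2)$ and $\delta p^2$ by $p_1^2$, at a cost $O(A^{7/3})$. Then \eqref{N}, \eqref{lin}, \eqref{means} and \eqref{cg} give
\begin{equation}\label{Rnew}
R^+=R-\tfrac12H_{ppp}\langle p_1^2\rangle+O(A^{7/3})=R-\Gamma\bar K+O(A^{7/3})=O(A^{7/3}).
\end{equation}

\medskip\noindent\emph{The Energy Defects:}
The same expansion gives
\begin{align*}
K^+&=K+\big[p\,\delta\tau-h-v\,\delta v\big]+\delta p\,(R+\delta\tau-h_p)+\frac{\delta p^2}{2c^2}-\frac{\delta v^2}2+O(\ve A^2),\\
F^+&=F-\big[p\,\delta v+v\,\delta p\big]-\delta p\,\delta v .
\end{align*}
Up to $O(A^{7/3})$, the brackets consist of $ph_p-h$ and of waves with $m\ne0$ and size at most $A$. By \eqref{twoscale} and Lemma~\ref{waves}, their images under $\Pi$ are $O(\ve\mu^2+A\mu)$.

By \eqref{lead}, the remaining terms involving the perturbation are $-\frac12(p_1^2/c^2+v_1^2)$ and $-p_1v_1$, up to $O(A^{7/3})$. Their mean parts are $-\bar K$ and $-\bar F$, by \eqref{means}. Their other parts are waves with $m\ne0$. With \eqref{cg} we obtain
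\begin{equation}\label{low}
\Pi K^+=O(A^{7/3}),\qquad \Pi F^+=O(A^{7/3}).
\end{equation}

The high frequencies are removed by the second potential. Let $\chi=-\partial_x^{-1}(1-\Pi)K^+$ and
\[
W_{q+1}=W^++(0,0,0,\chi_x,-\chi_t).
\]
This leaves $R^+$ unchanged and replaces $K^+$ by $\Pi K^+$. By Lemma~\ref{identity}, it replaces $F^+$ by
\[
F^++\partial_x^{-1}(1-\Pi)K^+_t=\Pi F^++\partial_x^{-1}(1-\Pi)\big(R^+p^+_t-H^{q+1}_s\,\overline S_t\big).
\]
The last term is $O\big(\lambda^{-1}(A^{7/3}\cdot\lambda A+\ell^{-5/6})\big)=O(A^{7/3})$. Finally, replacing $s^+=\sigma_{q+1}+\overline S$ by $\sigma_{q+1}+S$ changes the defects by $O(\ell^{1/6})$. Together with \eqref{Rnew} and \eqref{low}, this proves
\begin{equation}\label{sup}
\|(R_{q+1},K_{q+1},F_{q+1})\|_{C^0}\lesssim A^{7/3}.
\end{equation}

\medskip\noindent\emph{Closing the Induction:}
The $k$th derivatives of $\delta\tau$, $\ve G(\lambda x)$ and $K^+$ are $O(\ve\lambda^k)$. Those of $\delta p$ and $\delta v$ are $O(A\lambda^k)$. The first two steps changed the fields by $O(\mu)$. Hence, for $k=0,1$,
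\[
\|(W,\sigma)_{q+1}-(W,\sigma)_q\|_{C^k}\lesssim\ve\lambda^k,\qquad
\|(p,v)_{q+1}-(p,v)_q\|_{C^k}\lesssim A\lambda^k .
\]
Since $\ve\lambda^{1/24}\approx A^{1/72}$ and $A\lambda^{1/16}\approx A^{1/48}$, interpolation gives \eqref{ind2}. The gradient bound in \eqref{ind1} follows from $\ve\lambda\approx A^{-15}$ and $A_{q+1}^{-13}=A^{-15.08}$.

The new defects are $O(A^{-3})$ in $C^{1/6}$. Interpolating with \eqref{sup}, their $C^\nu$ norm is at most
\[
CA^{\frac73(1-6\nu)-18\nu}\le CA^{2.33}\le A^{2.32}=A_{q+1}^2 .
\]
This is \eqref{ind1} at step $q+1$.

Every operation was causal. In particular, $c(x,t_j)$ is used only at times later than $t_j$, and $\Pi$ acts only in $x$. The function $\sigma_{q+1}$ does not involve $S$. This proves Proposition~\ref{iteration} and Theorem~\ref{main}. \hfill$\Box$

\section{Proof of Theorem \ref{pressure}}

We use the commutator argument of \cite{CET,DE}, but mollify only in time, at scale $\ell$. Apply Lemma~\ref{identity} to the mollifications of $(\tau,v,p,E,pv)$ and $s$. By continuity, $K$ and $F$ tend to zero locally uniformly as $\ell\to0$. Also $H_s(\bar p,\bar s)\bar s_t\to H_s\Sigma$ weakly as measures. It therefore suffices to show that $R\bar p_t\to0$ in $L^1_{loc}$.

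We have $R=\overline{H_p(p,s)}-H_p(\bar p,\bar s)$. Let $\Delta p$ and $\Delta s$ denote time increments of length at most $2\ell$, averaged against the kernel in the obvious way. Taylor's formula gives
\[
|R|\lesssim\sup|H_{ppp}|\;\overline{|\Delta p|^2}+o(1)\,\overline{|\Delta s|},\qquad
|\bar p_t|\lesssim\ell^{-1}\,\overline{|\Delta p|}=o(1/\ell).
\]
Because $s$ is bounded and monotone in $t$, the increment $\Delta s$ is $O(\ell)$ in $L^1_{loc}$. Thus, for $O'\Subset O''\Subset O$,
\[
\|R\bar p_t\|_{L^1(O')}\lesssim\sup|H_{ppp}|\;\ell^{-1}\sup_{|h|\le2\ell}\|p(\cdot,\cdot+h)-p\|^3_{L^3(O'')}+o(1).
\]
This tends to zero under either hypothesis. Since $H_s>0$, we get $\Sigma=0$. \hfill$\Box$

\section{Proof of Theorem \ref{entropy}}\label{sec:entropy}

We may assume $\alpha<\beta\le1/2$. Put
\[
\kappa=\tfrac1{20}\min(\alpha^2,\beta-\alpha),\qquad \eta=\tfrac1{10}\kappa\alpha(1-2\alpha).
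\]
We shall prove that $(p,v)\in C^{\alpha+2\eta}_{loc}$. Since $\eta$ is continuous and positive for $0<\alpha<\beta$, repetition then reaches every exponent below $\beta$. The statement about $\Sigma$ follows from Theorem~\ref{pressure}.

The idea is to show that each family of sound waves satisfies an approximate Burgers equation, whose characteristics cannot cross. All estimates are local, and the sign of $H_{ppp}$ is locally constant.

\medskip\noindent\emph{Structure in a Small Box:}
Consider a box with sides $O(d)$ centered at $(x_*,t_*)$. In this section a star denotes the value at the center. Let $\omega(x)$ be the oscillation of $s(x,\cdot)$ over the time interval of the box. We claim that, in the box,
\begin{gather}
v\pm p/c_*=f_\pm\big(x\mp c_*(t-t_*)\big)+O(d^{\alpha+\alpha^2/2}),\qquad f_\pm:=(v\pm p/c_*)(\cdot,t_*),\label{dalembert}\\
\frac1d\int\omega\,dx\lesssim d^{2\alpha+\alpha^2/2}.\label{omega}
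\end{gather}

Write $p'=p-p_*$ and $v'=v-v_*$. Combining the three equations \eqref{lag} shows that $H-p'H_p+\frac12v'^2$ is a conserved density with flux $p'v'$. Taylor's formula in $p$ turns this into
\begin{equation}\label{acoustic}
\partial_tH(p_*,s)=-\partial_t\Big[\frac{v'^2}2+\frac{p'^2}{2c_*^2}+O\big(d^{2\alpha}(d^\alpha+\osc s)\big)\Big]-\partial_x(p'v').
\end{equation}
The left side is a nonnegative measure comparable to $\Sigma$. Testing with a cutoff at scale $d$ gives
\begin{equation}\label{omega0}
\frac1d\int\omega\,dx\lesssim d^{2\alpha}.
\end{equation}
Together with the spatial regularity of $s$, this shows that $s\in C^{\beta_1}$ in space and time, where $\beta_1=\min(\beta,2\alpha)\ge\alpha+20\kappa$.

Next, $\tau=H_p(p_*,s(x,t_*))-p'/c_*^2+e_0$, where $|e_0|\lesssim d^{2\alpha}+\omega(x)$. The first term does not depend on $t$. Therefore
\begin{equation}\label{wave}
v_x+p_t/c_*^2=\partial_te_0,\qquad (\partial_t\pm c_*\partial_x)(v\pm p/c_*)=\pm c_*\partial_te_0 .
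\end{equation}
Mollify at scale $d'=d^{1+\alpha/2}$ and integrate along lines of slope $\pm c_*$. By \eqref{omega0}, the right side contributes $O(d^{1+2\alpha}/d')=O(d^{3\alpha/2})$. The mollification error is $O(d'^\alpha)$. This proves \eqref{dalembert}.

Now insert \eqref{dalembert} into \eqref{acoustic}. The two travelling waves satisfy the acoustic energy balance exactly. Hence the right side of \eqref{acoustic} is the space-time divergence of a field of size $O(d^{2\alpha+\alpha^2/2})$. Testing again proves \eqref{omega}.

\medskip\noindent\emph{The Equation along a Coarse Characteristic:}
Fix a point and a small $h>0$. Set
\[
\Lambda=h^{1-\kappa},\qquad d=h^{1-4\kappa},\qquad \ve=d^{\alpha+\alpha^2/2}\le h^{\alpha+\kappa}.
\]
Let a bar denote space-time mollification at scale $\Lambda$. Let $X(t)$ be the curve through the given point with $\dot X=c(t):=c(\bar p,\bar s)(X(t),t)$. Write $p_\circ(t)$ and $v_\circ(t)$ for the values of $\bar p$ and $\bar v$ on this curve.

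We have $\dot p_\circ,\dot c=O(\Lambda^{\alpha-1})$. Applying \eqref{wave} and \eqref{omega0} in boxes of size $\Lambda$ gives
\begin{equation}\label{riem}
\dot v_\circ+\dot p_\circ/c=c\,(\bar v_x+\bar p_t/c^2)=O(\Lambda^{2\alpha-1}).
\end{equation}
Let $\mathring s$ be the mollification of $s$ in time only, at scale $\Lambda$. In the strip $|y|\le\Lambda$, where $y=x-X(t)$, define
\[
\tilde p=p-p_\circ,\qquad \tilde v=v-v_\circ,\qquad \tilde\tau=\tau-H_p(p_\circ,\mathring s),\qquad r=\tilde v-c\tilde\tau .
\]
Let $\omega$ now denote the oscillation of $s(x,\cdot)$ over $[t-\Lambda,t+\Lambda]$, so that $|s-\mathring s|+\Lambda|\mathring s_t|\lesssim\omega$. At fixed $x$,
\[
\tilde\tau_t=\tilde v_x+\dot p_\circ/c^2+O(\Lambda^{2\alpha-1}+\omega/\Lambda),\qquad \tilde v_t+\tilde p_x=-\dot v_\circ .
\]
Taylor's formula gives
\[
\tilde p+c^2\tilde\tau=\Gamma(t)\,\tilde p^2+O(\Lambda^{\alpha+\beta_1}+\omega),\qquad
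r=\tilde v+\tilde p/c+O(\Lambda^{2\alpha}+\omega),
\]
where $\Gamma(t)$ is evaluated at $(\bar p,\bar s)$ on the curve. With \eqref{riem}, we obtain in the variables $(y,t)$
\begin{equation}\label{req}
\partial_tr+\partial_y\big[\Gamma\tilde p^2+O(\Lambda^{\alpha+\beta_1}+\omega)\big]=O(\Lambda^{2\alpha-1}+\omega/\Lambda).
\end{equation}

\medskip\noindent\emph{Averaging out the Opposite Family:}
Let $\langle\cdot\rangle$ denote mollification in $t$ at scale $d$, at fixed $y$, and put $\mathsf r=\langle r\rangle$. The lines $y=\mathrm{const}$ are graphs over $x$ with slope comparable to one. Hence \eqref{omega} gives
\[
\langle\omega\rangle\lesssim d^{2\alpha+\alpha^2/2}\le h^{2\alpha+\kappa}.
\]

Fix a time $t_*$, and use \eqref{dalembert} in a box of size $O(d)$ centered at $(x_*,t_*)=(X(t_*),t_*)$. In this box $c(t)=c_*+O(d^\alpha)$, and $X$ is within $O(d^{1+\alpha})$ of a straight line of speed $c_*$. Therefore
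\[
\tilde v+\tilde p/c=\rho(y)+O(\ve),\qquad \tilde v-\tilde p/c=w(z,y)+O(\ve),
\]
where $z=x_*+2c_*(t-t_*)$ and
\[
\rho(y)=f_+(x_*+y)-\bar f_+(x_*),\qquad w(z,y)=f_-(z+y)-\bar f_-(z).
\]
Here $\bar f_\pm$ are mollifications of $f_\pm$ at scale $\Lambda$. Both $\rho$ and $w$ are $O(\Lambda^\alpha)$, and
\begin{equation}\label{trace}
\mathsf r(y,t_*)=\rho(y)+O(\ve).
\end{equation}

We have $\tilde p=\frac12c_*(\rho-w)+O(\ve)$. The function $w$ is an average of differences of translates of $f_-$ by $O(\Lambda)$. Moving the translations onto the averaging kernel gives $\langle w\rangle=O(\Lambda d^{\alpha-1})$. Translating $z$ by $-y$ in the same way gives
\[
\langle w^2\rangle=\big\langle(f_-(z)-\bar f_-(z-y))^2\big\rangle+O(\Lambda^{1+2\alpha}/d).
\]
The first term on the right has $y$-derivative $O(\Lambda^{2\alpha-1})$, so it can be moved to the right side of \eqref{req}.

The remaining errors in the flux are
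\[
O\big(\Lambda^{1+\alpha}d^{\alpha-1}+\Lambda^\alpha\ve+\Lambda^{\alpha+\beta_1}+\langle\omega\rangle\big).
\]
The first equals $h^{2\alpha+\kappa(3-5\alpha)}\le h^{2\alpha+\kappa/2}$. The others are at most $h^{2\alpha+\kappa}$, by the choice of $\kappa$. Averaging \eqref{req} thus yields
\begin{equation}\label{burgers}
\mathsf r_t+\big(k(t)\,\mathsf r^2+e_1\big)_y=e_2,\qquad
|e_1|\lesssim h^{2\alpha+\kappa/2},\qquad |e_2|\lesssim h^{2\alpha-1+\kappa(1-2\alpha)}.
\end{equation}
Here $k=c^2\Gamma/4$ is continuous, has a fixed sign, and is bounded away from zero.

\medskip\noindent\emph{Characteristics Cannot Cross:}
We adapt an argument of Dafermos \cite{Daf}. Put
\[
t_1=h^{1-\alpha-2\eta},\qquad \ell=h^{1+2\eta/\alpha}.
\]
Let $y(t)$ solve $\dot y=2k\,\mathsf r(y,t)$, starting within distance $h$ of $y=0$. For times up to $t_1$ in either direction it stays well inside the strip, because $h+t_1\Lambda^\alpha\ll\Lambda$. By \eqref{burgers},
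\[
\frac{d}{dt}\,\frac1\ell\int_0^\ell\mathsf r(y(t)\pm\xi,t)\,d\xi
=\mp\frac k\ell\big(\mathsf r(y\pm\ell,t)-\mathsf r(y,t)\big)^2+O\Big(\frac{\sup|e_1|}{\ell}+\sup|e_2|\Big).
\]
Up to the error term, one of these two averages is nonincreasing and the other is nondecreasing. By \eqref{trace}, both are within $O(\ell^\alpha+\ve)$ of $\mathsf r(y(t),t)$. Hence the variation of $\mathsf r$ along the curve is at most a constant times
\[
\ell^\alpha+\ve+h^{\alpha+\kappa/2-2\eta-2\eta/\alpha}+h^{\alpha+\kappa(1-2\alpha)-2\eta}\lesssim h^{\alpha+2\eta}.
\]

Start two such curves from $y=0$ and $y=h$. Suppose that the initial values of $\mathsf r$ differ by more than $Ch^{\alpha+2\eta}$, with $C$ large. Then the values remain different, with the same sign. The relative speed of the curves exceeds $h^{\alpha+2\eta}=h/t_1$. They therefore meet within time $t_1$, either forward or backward. At the meeting point the two values of $\mathsf r$ coincide, which is a contradiction.

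By \eqref{trace}, it follows that $|f_+(x_*+h)-f_+(x_*)|\lesssim h^{\alpha+2\eta}$. The symmetry $(x,v)\mapsto(-x,-v)$ gives the same bound for $f_-$. Thus $p$ and $v$ are $C^{\alpha+2\eta}$ in $x$. Applying \eqref{dalembert} in boxes of size $h$ gives the same regularity in $t$.

Finally, the spatial regularity of $s$ was used only to control the dependence of $H_{pp}$, and of its derivatives in $p$, on $s$. If $H_{pps}\equiv0$ there is no such dependence. The same proof then applies with $\beta=1/2$ and $\beta_1=2\alpha$, without the term $\osc s$ in \eqref{acoustic}. \hfill$\Box$

\end{document}
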